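\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\AAA}{\mathcal{A}}
\newcommand{\ZZZ}{\mathcal{Z}}
\newcommand{\RRR}{\mathcal{R}}
\newcommand{\TTT}{\mathcal{T}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\NNN}{\mathcal{N}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\pa}{\partial}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Prob}{\mathrm{Prob}}

\begin{document}

\title{Oscillatory motions have density zero at infinity in the three body problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the spatial three body problem at negative energy. An orbit is oscillatory if one of the bodies makes arbitrarily long excursions and always comes back. Kolmogorov and Alekseev conjectured that these orbits have Lebesgue measure zero. Their existence is known, and in restricted models so are lower bounds for their Hausdorff dimension. Here we bound their size from above. Take any positive masses such that the two bodies of the inner binary have different masses. Consider the apocenter passages of the third body at distance at least $R$ and with total angular momentum at most $c$. We prove that the proportion of those which lie on oscillatory or bounded orbits tends to zero as $R\to\infty$ and then $c\to\infty$.

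The proof compares the energy of the third body with a random walk. The steps of the walk are exponentially small, and no asymptotic formula is available for them at general eccentricities and inclinations. We replace such a formula by estimates of plurisubharmonic functions and by a counting argument based on the invariance of volume. For the restricted planar circular problem, with any mass ratio and a fixed large Jacobi constant, we also prove that oscillatory motions are nowhere dense and that almost all of them have zero Lyapunov exponents. The conjecture itself remains open.
\end{abstract}

\tableofcontents

\section{Introduction}
The three body problem describes three points $q_0,q_1,q_2\in\RR^3$, of masses $m_0,m_1,m_2>0$, which attract each other according to Newton's law. Its Hamiltonian is
\begin{equation}\label{def:H}
H=\sum_i\frac{|p_i|^2}{2m_i}-\sum_{i<j}\frac{m_im_j}{|q_i-q_j|},
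\end{equation}
and it preserves the total angular momentum $\Theta$. We keep the center of mass at the origin and fix a value $h<0$ of the energy.

Chazy~\cite{Cha22} showed that, at negative energy, a solution defined as $t\to\pm\infty$ has one of four behaviors:
\begin{itemize}
\item $HE^\pm$ (hyperbolic-elliptic): two bodies stay at bounded distance and the third one escapes with positive limit speed.
\item $PE^\pm$ (parabolic-elliptic): the same, with zero limit speed.
\item $B^\pm$ (bounded): all mutual distances stay bounded.
\item $OS^\pm$ (oscillatory): the largest mutual distance has infinite upper limit and finite lower limit.
\end{itemize}
For each combination of a past and a future class, except $OS^-\cap OS^+$, it is known whether the measure is positive or zero (see the tables in~\cite{Ale81}). In particular,
\begin{equation}\label{eq:capture}
HE^-\text{ and }HE^+\text{ differ by a set of measure zero.}
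\end{equation}
By scaling, this holds on each negative energy level. For the missing combination, Alekseev~\cite{Ale81} records the conjecture, which he attributes to Kolmogorov, that the measure is zero.

The first oscillatory motions were found by Sitnikov~\cite{Sit60}, and Alekseev~\cite{Ale81} and Moser~\cite{Mos73} explained them through symbolic dynamics. In the restricted planar circular problem they were obtained by Llibre and Sim\'o~\cite{LS80} for small mass ratio, and by Guardia, Mart\'in and Seara~\cite{GMS16} for every mass ratio. In the planar problem with three positive masses they were obtained by Moeckel~\cite{Moe07} for a large open set of masses, and by Guardia, Mart\'in, Paradela and Seara~\cite{GMPS22} whenever the masses are not all equal.

Less is known about how many they are. Gorodetski and Kaloshin~\cite{GK26} proved that, in two restricted models, they have full Hausdorff dimension for a residual subset of an open set of parameters (see also~\cite{GMP24}). All these results bound the set from below. We know of no estimate from above near infinity, which is the region that every oscillatory orbit must visit and where KAM theory does not apply.

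To state such an estimate, let $Q_1=q_1-q_0$, let $Q_2$ be the position of $q_2$ relative to the center of mass of $q_0$ and $q_1$, and put $r=|Q_2|$. For $R$ large with respect to $c$, consider the set of apocenter passages
\[
\AAA_{R,c}=\left\{H=h,\quad |\Theta|\le c,\quad |Q_1|\le 2m_0m_1/|h|,\quad r\ge R,\quad \dot r=0\right\}.
\]
It is transversal to the flow. The fifth power of the symplectic form defines on it a finite measure $\nu$, the flux of the Liouville measure. Up to relabeling the bodies, an oscillatory orbit with $|\Theta|\le c$ meets $\AAA_{R,c}$ for every $R$. Our main result is the following.

\begin{theorem}[Main Theorem: version 1]\label{th:main1}
Fix any masses with $m_0\ne m_1$ and any $h<0$. Then oscillatory motions have density zero at infinity, in the sense that
\[
\lim_{c\to\infty}\ \limsup_{R\to\infty}\ \frac{\nu\left(\AAA_{R,c}\cap(OS^-\cup OS^+)\right)}{\nu(\AAA_{R,c})}=0 .
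\]
\end{theorem}

No mass is assumed small, and all eccentricities and inclinations are included. If the masses are pairwise different, any of the three bodies can play the role of $q_2$. The proof excludes bounded motions as well, and tells how large $R$ has to be.

\begin{theorem}[Main Theorem: version 2]\label{th:main2}
Fix any masses with $m_0\ne m_1$, any $h<0$ and any $\varepsilon>0$. There exist $c_0$ and $\beta^*$ such that, for $c\ge c_0$ and $R\ge e^{\beta^*c^3}$,
\[
\nu\left(\AAA_{R,c}\setminus(HE^-\cap HE^+)\right)\le\varepsilon\,\nu(\AAA_{R,c}).
\]
\end{theorem}

In the model of~\cite{GMS16} we obtain two further bounds, which hold at fixed values of the parameters and on the whole energy level.

\begin{theorem}\label{th:restricted}
Consider the restricted planar circular three body problem with any mass ratio $\mu\in(0,1/2]$. There exists $G^*$ such that, for $G_0>G^*$, in the level $\mathcal J=-G_0$ of the Jacobi constant
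\begin{itemize}
\item the set $OS^-\cup OS^+$ is nowhere dense, and
\item Lebesgue almost every point of this set has zero Lyapunov exponents.
\end{itemize}
\end{theorem}

These theorems fall short of the conjecture. Theorem~\ref{th:main2} is an asymptotic form of it, much as~\cite{GKZ19} is an asymptotic form of Alekseev's conjecture on collision orbits. Theorem~\ref{th:restricted} proves its Baire category version in the restricted model, and shows that a counterexample there could not come from a chaotic sea. It does not rule out a set of positive measure with zero exponents.

The picture behind Theorem~\ref{th:main2} is the Kepler map of Petrosky~\cite{Pet86} and of Chirikov and Vecheslavov~\cite{CV89}. At each pericenter passage the third body receives a kick of energy which depends on the phase of the binary, and the long excursion that follows makes the next phase look random. The difficulty is that the kick is exponentially small in $c^3$. It has been computed in~\cite{GMPS22} for planar, nearly circular binaries, which form a set of measure zero in our problem. We use that computation only as a lower bound at one point. From it we deduce that, for most configurations, the kick is close to a nonconstant trigonometric polynomial of bounded degree. Its amplitude stays unknown and may change by large factors from one passage to the next. This does no harm, because we look at the past and the future together and use only that a sequence has few strict local maxima.

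We rely on several known techniques: Neishtadt's exponential averaging~\cite{Nei84}, the propagation of lower bounds for analytic functions in the spirit of Cartan's lemma, and Dolgopyat's standard curves (see for instance~\cite{Dol08}). Counting strict maxima is a familiar device for stationary sequences. The proof of Theorem~\ref{th:restricted} combines the transversality proved in~\cite{GMS16} with Pesin theory.

In Section~\ref{sec:infinity} we state Theorems~\ref{th:return}, \ref{th:splitting} and~\ref{th:walk} on the dynamics near infinity, and deduce the Main Theorem from them. They are proved in Sections~\ref{sec:return}, \ref{sec:splitting} and~\ref{sec:walk}, respectively. Section~\ref{sec:restricted}, which is independent of the others, contains the proof of Theorem~\ref{th:restricted}. An estimate on plurisubharmonic functions is deferred to Appendix~\ref{app}.

\section{The dynamics close to infinity}\label{sec:infinity}

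\subsection{The three body problem as a system with two time scales}
In Jacobi coordinates, \eqref{def:H} reads
\[
H=H_1+\frac{p_r^2}{2\mu_2}+\frac{\Gamma^2}{2\mu_2r^2}-\frac Mr+W .
\]
Here $H_1$ is the Kepler Hamiltonian of the binary, $\mu_2$ and $\Gamma$ are the reduced mass and the modulus of the angular momentum of the outer motion, $M=m_2(m_0+m_1)$, and $W=\OO(|Q_1|^2r^{-3})$.

For the binary we use Poincar\'e variables $(\lambda,\Lambda,w)\in\TT\times\RR\times\RR^4$, where $\TT=\RR/2\pi\ZZ$. They are analytic canonical coordinates on the elliptic motions with eccentricity less than $1$ and inclination less than $\pi$, and $H_1=H_1(\Lambda)$. Let $H_1(\Lambda_0)=h$. For $\Lambda=\Lambda_0$, the variable $w$ ranges over an open ellipsoid $\mathcal W$, whose center $w=0$ is the horizontal prograde circle. For $Q_2$ we use the radius $r$, the latitude $\vartheta$ and the longitude $\varphi$.

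Given $c\gg1$, we write the momenta conjugate to these two angles as $cp_\vartheta$, $cp_\varphi$, and we set
\[
r=\frac{c^2}{\mu_2M}\,\frac1u,\qquad p_r=\frac{\mu_2M}{c}\,y,\qquad \Gamma=cG,\qquad \omega=\frac{H_1'(\Lambda_0)}{\mu_2M^2}\,c^3 .
\]
We call $\zeta=(\vartheta,\varphi,p_\vartheta,p_\varphi,w)$ the slow variables. On $\{H=h\}$ we take $s=\lambda/\omega$ as time. The motion is then given by the Hamiltonian $K=\omega c^{-1}(\Lambda_0-\Lambda)$ and the symplectic form
\[
dy\wedge d(1/u)+\Omega,\qquad \Omega=dp_\vartheta\wedge d\vartheta+dp_\varphi\wedge d\varphi+c^{-1}\Omega_w,
\]
where $\Omega_w$ is the standard form in $w$. Solving $H=h$ for $\Lambda$, we get
\begin{equation}\label{def:K}
K=\Psi(K_0)+c^{-4}u^3V(u,y,\zeta,\omega s),\qquad K_0=\frac{y^2}2+\frac{G^2u^2}2-u,
\end{equation}
with $\Psi(t)=t+\OO(c^{-2}t^2)$.

For small $\delta>0$ we consider the compact connected set
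\[
\ZZZ=\ZZZ_\delta=\left\{\delta\le G\le2-\delta,\quad p_\varphi\ge\delta G,\quad w\in(1-\delta)\overline{\mathcal W}\right\},
\]
which is invariant under the geodesic flow of the sphere. For $c$ large, $V$ is holomorphic and uniformly bounded when $(u,y)$ lies in any fixed polydisc and $(\zeta,\lambda)$ lies in a fixed complex neighborhood of $\ZZZ\times\TT$.

\medskip
\noindent\textbf{Notation.} \emph{Constants, including those implicit in $\OO$ and $\asymp$, never depend on $c$, which is always taken large enough. Functions of the slow variables are defined on a neighborhood of $\ZZZ$ independent of $c$, which we shrink finitely many times without mention.}

\subsection{Main results: the return map and the random walk}
The first theorem describes the map from one apocenter to the next.

\begin{theorem}\label{th:return}
There exist $\gamma,E_0>0$ such that, with $\eta=e^{-\gamma\omega}$, the following holds. The distant apocenter passages carry two systems of coordinates $(\theta,E,z)\in\TT\times(-E_0,0)\times\ZZZ$, called incoming and outgoing, with these properties.
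\begin{enumerate}
\item Both systems cover the passages with $\zeta\in\ZZZ_{2\delta}$ and $u$ small. In both, $E=-u(1+\OO(u))$ and $\nu=c^3\omega^{-1}d\theta\,dE\,dz$.
\item The change from outgoing to incoming coordinates is
\[
\FF(\theta,E,z)=\left(\theta+\omega\TTT(E,z),\,E,\,\sigma_E(z)\right)+\OO(|E|^{10}),
\]
where the error is estimated with two derivatives. The map $\sigma_E(z)$ is analytic in $(E,z)$ for $|E|<E_0$, is $\OO(c^{-2})$ close to $z$ in $C^2$, and preserves the volume $dz$. Moreover,
\begin{equation}\label{eq:twist}
\pa_E\TTT\asymp|E|^{-5/2},\qquad \pa_E^i\pa_z^j\TTT=\OO\left(|E|^{-3/2-i}\right).
\end{equation}
The map $\FF^{-1}$ has the same form, with the opposite sign of the twist.
\item There is a map $S$, defined for $|E|<E_0$ and exact symplectic for $\Omega-\omega^{-1}dE\wedge d\theta$, such that $\|S-\Id\|_{C^4}\le\eta$. Let $x$ be the incoming coordinates of a passage. If $E<0$ at $S(x)$, then $S(x)$ gives the outgoing coordinates of the next passage. If $E>0$ at $S(x)$, the orbit belongs to $HE^+$. The same holds in the past, with $S^{-1}$ and $HE^-$.
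\end{enumerate}
\end{theorem}

We write the $E$ component of $S$ as
\begin{equation}\label{def:g}
E+g(\theta,z)+E\,g_1(\theta,E,z),\qquad \|g_1\|_{C^3}\le\eta .
\end{equation}
Thus $g$ is the energy gained by an orbit that arrives parabolically. It measures the splitting of the invariant manifolds of infinity. From now on, $\sigma=\sigma_0$ and $\kappa=1/100$.

\begin{theorem}\label{th:splitting}
Assume $m_0\neq m_1$ and fix $n\ge1$. There exist $\beta$ and $\ell_0$, independent of $c$, and functions $f_\ell$, $|\ell|\le\ell_0$, holomorphic on a fixed complex neighborhood of $\ZZZ$, with the following properties. Put
\[
p_z(\theta)=\sum_{|\ell|\le\ell_0}f_\ell(z)e^{i\ell\theta},\qquad a(z)=\max_{|\ell|\le\ell_0}|f_\ell(z)| .
\]
\begin{enumerate}
\item For real arguments, $p_z$ is real, $a\le2\eta$, and $g(\theta,z)-p_z(\theta)$ has $C^2$ norm at most $\eta e^{-\beta\omega}$.
\item Call a real point $z$ regular if
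\begin{equation}\label{def:regular}
a(z)\ge e^{-\beta\omega},\qquad \sup_{|z'-z|\le1/c}a(z')\le\eta^{-\kappa}a(z),\qquad |f_0(z)|\le \tfrac12a(z),
\end{equation}
where $z'$ is complex. Call it $n$-regular if $\sigma^jz$ is regular for $|j|\le n$. Then the points of $\ZZZ$ which are not $n$-regular have volume at most $1/n$.
\end{enumerate}
\end{theorem}

To each $n$-regular point $z$ we attach a random walk. Let $\phi_j$, $j\in\ZZ$, be independent and uniformly distributed on $\TT$, put $X_j=p_{\sigma^jz}(\phi_j)$, and define
\begin{equation}\label{def:pi}
\begin{split}
\pi^+(z)&=\Prob\left(X_0+\dots+X_{j-1}<0\ \text{ for }1\le j\le n\right),\\
\pi^-(z)&=\Prob\left(X_{-1}+\dots+X_{-j}>0\ \text{ for }1\le j\le n\right).
\end{split}
\end{equation}

\begin{theorem}\label{th:walk}
In the setting of Theorem~\ref{th:splitting}, let $z$ be $n$-regular and $-\eta e^{-\beta\omega}\le E<0$.
\begin{itemize}
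\item If $|\xi-z|\le\eta^{1/2}$, the proportion of angles $\theta$ for which the passage with incoming coordinates $(\theta,E,\xi)$ is not in $HE^+$ is at most $\pi^+(z)+o(1)$.
\item If $|\xi-\sigma^{-1}z|\le\eta^{1/2}$, the proportion of angles $\theta$ for which the passage with outgoing coordinates $(\theta,E,\xi)$ is not in $HE^-$ is at most $\pi^-(z)+o(1)$.
\end{itemize}
Here $o(1)\to0$ as $c\to\infty$, uniformly in $z$, $\xi$ and $E$.
\end{theorem}

\subsection{From the random walk to the density of oscillatory motions}
We do not know $\pi^+$ or $\pi^-$, but they can seldom be large at the same time.

\begin{lemma}\label{lem:records}
The integral of $\pi^+\pi^-$ over the $n$-regular points of $\ZZZ$ is at most $C/n$, with $C$ independent of $n$.
\end{lemma}

\begin{proof}
The integral is the measure of the set $\mathcal E$ of pairs $(z,(\phi_j))$, with $z$ $n$-regular, for which both events in~\eqref{def:pi} occur. The map $\hat\sigma(z,(\phi_j))=(\sigma z,(\phi_{j+1}))$ is injective and preserves the measure. If a pair and its image under $\hat\sigma^j$, $1\le j\le n$, both belonged to $\mathcal E$, then $X_0+\dots+X_{j-1}$ would be both negative and positive. Hence $\mathcal E,\hat\sigma\mathcal E,\dots,\hat\sigma^n\mathcal E$ are disjoint. For $c$ large, they all lie over a fixed neighborhood of $\ZZZ$.
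\end{proof}

\begin{proof}[Proof of Theorems~\ref{th:main1} and~\ref{th:main2}]
It is enough to prove Theorem~\ref{th:main2}. By~\eqref{eq:capture}, we have to estimate the proportion of passages which lie in neither $HE^-$ nor $HE^+$. Call them trapped.

Let $u_R=c^2/(\mu_2MR)$. On $\{\dot r=0\}$ we have $\nu=c^3\omega^{-1}d\lambda\,dK\,d\zeta$, and the condition $r\ge R$ reads $0<-K\le u_R(1+o(1))$. So the passages with $r\ge R$ and $\Gamma\le c$ have flux $\asymp c^2/R$. Since $|\Theta|-\Gamma$ is bounded, after doubling $c$ we may replace the condition $|\Theta|\le c$ by $\Gamma\le c$. By rotation invariance, the proportion of trapped passages does not change if we also impose $p_\varphi>0$. The passages with $\zeta\notin\ZZZ_{2\delta}$ then form a proportion $\OO(\delta)$, and we fix $\delta$ small in terms of $\varepsilon$. By Theorem~\ref{th:return}, it remains to show that the trapped points occupy a small proportion of the slab
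\[
\mathcal S=\TT\times[-2u_R,0)\times\ZZZ
\]
of incoming coordinates.

Fix $n$, and take $\beta^*$ such that $4u_R\le\eta e^{-\beta\omega}$ whenever $R\ge e^{\beta^*c^3}$. Let $\ZZZ^\pm$ be the set of $n$-regular points with $\pi^\pm\le n^{-1/4}$. By Theorem~\ref{th:splitting} and Lemma~\ref{lem:records}, the set $\ZZZ\setminus(\ZZZ^+\cup\ZZZ^-)$ has volume $\OO(n^{-1/2})$.

By the first part of Theorem~\ref{th:walk}, the trapped points of $\mathcal S$ with $z\in\ZZZ^+$ have volume at most $C(n^{-1/4}+o(1))u_R$. A point of $\mathcal S$ with $z\in\ZZZ^-$ has outgoing coordinates $(\theta,E,\xi)$ with $-4u_R\le E<0$ and $|\xi-\sigma^{-1}z|\le\eta^{1/2}$. Since $\FF$ preserves volume, the second part of Theorem~\ref{th:walk} gives the same bound for these points. Altogether, the trapped proportion of $\mathcal S$ is $\OO(n^{-1/4})+o(1)$. We choose first $n$ and then $c_0$ large.
\end{proof}

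\section{The return map: proof of Theorem~\ref{th:return}}\label{sec:return}

\subsection{Averaging up to infinity}
We follow the scheme of~\cite{Nei84}. The additional observation is that every step gains a power of $u$.

\begin{lemma}\label{lem:average}
There exist $\gamma>0$ and a real-analytic canonical change of variables, periodic in $\lambda$ and of the form $\Id+\OO(\omega^{-1}u^3)$ in $(u,y,\zeta)$, which transforms~\eqref{def:K} into $N(u,y,\zeta)+\RRR(u,y,\zeta,\omega s)$. On a fixed complex domain, and for every fixed $m$,
\[
N=\Psi(K_0)+\OO(c^{-4}u^3),\qquad \RRR=\OO(\eta^2u^m),\qquad \eta=e^{-\gamma\omega}.
\]
\end{lemma}

\begin{proof}
The Poisson bracket is
\[
\{f,f'\}=u^2(f_yf'_u-f_uf'_y)+\{f,f'\}_{\vartheta,\varphi}+c\{f,f'\}_w .
\]
Suppose that after $j$ steps the Hamiltonian is $N_j+\RRR_j$. Assume that $N_j-\Psi(K_0)$ is independent of $\lambda$, divisible by $u^3$ and of size $\OO(c^{-4})$, and that $\RRR_j$ is divisible by $u^{3+j}$ with $\|\RRR_j\|\le C2^{-j}c^{-4}$. Let $\bar\RRR_j$ be its average in $\lambda$ and solve $\omega\pa_\lambda F_j=\RRR_j-\bar\RRR_j$, so that $\|F_j\|\le C\|\RRR_j\|/\omega$. Let $\Phi^t$ be the flow of $F_j$ with $\lambda$ frozen. The change $\Phi^1$ produces $N_{j+1}=N_j+\bar\RRR_j$ and
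\[
\RRR_{j+1}=\int_0^1\left\{N_{j+1}+t(\RRR_j-\bar\RRR_j),F_j\right\}\circ\Phi^t\,dt .
\]
The vector field of $K_0$ is divisible by $u^2$, so $\RRR_{j+1}$ is divisible by $u^{4+j}$.

Shrink the domain in $(u,y,\zeta)$ by $A/\omega$. Since $\omega\asymp c^3$, Cauchy estimates show that the vector field of $F_j$ is $\OO(2^{-j}/(A\omega))$ and that
\[
\|\RRR_{j+1}\|\le C\left(\frac\omega A+c\cdot c^{-4}\,\frac{\omega^2}{A^2}\right)\|F_j\|\le\frac12\|\RRR_j\|,
\]
if $A$ is a large constant. We can therefore make a number of steps proportional to $\omega$ and still keep a fixed domain. The last remainder is exponentially small and divisible by $u^m$, and the maximum principle in $u$ gives the bound.
\end{proof}

In the rest of this section we use the new variables.

\subsection{The averaged system}
The vector field of $N$ is $u^2Y$, where $Y$ is analytic across $u=0$. Denote by $\psi$ the time of $Y$. Up to $\OO(c^{-2})$, the field $Y$ is
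\[
u'=-y,\qquad y'=G^2u-1,\qquad w'=0,
\]
together with the geodesic flow of the sphere at speed $G$. All the orbits of this limit system have period $2\pi/G$.

On the pericenter section $\{y=0,\ u\approx2/G^2\}$ we take the coordinates $E=N$ and $z=\zeta$. The return map of $Y$ is $(E,z)\mapsto(E,\sigma_E(z))$. It is analytic for $|E|<E_0$ and $\OO(c^{-2})$ close to the identity. For $E<0$ it is also the return map of the flow of $N$, so $\sigma_E$ preserves $\Omega$, and hence $dz$. By analyticity, the same holds for all $E$.

Along the orbit of $(E,z)$, the function $u$ has a nondegenerate minimum $u_*=-E(1+\OO(E))$. By the Morse lemma with parameters, near this minimum $u=u_*+t^2$ and $d\psi=J(t,E,z)\,dt$, where $J$ is analytic and $J(0,0,z)=\sqrt2$. Therefore, for $E<0$, the return time of the flow of $N$ is
\[
\TTT(E,z)=\int\frac{d\psi}{u^2}=\int_{-t_0}^{t_0}\frac{J(t,E,z)}{(u_*+t^2)^2}\,dt+\text{(an analytic function)}.
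\]
Differentiation under the integral gives~\eqref{eq:twist}. The same formula shows that the times $\TTT_+$ from pericenter to apocenter and $\TTT_-$ from apocenter to pericenter satisfy $\TTT_\pm^2|E|^3\to\pi^2/8<3/2$ as $E\to0$. Their derivatives grow at most like powers of $1/|E|$.

Let $Z(\tau,E,z)$ be the point reached from the pericenter $(E,z)$ after time $\tau$ under the flow of $N$. In these coordinates the symplectic form is $dE\wedge d\tau+\Omega$. Write $\langle\tau\rangle=1+|\tau|$.

\begin{lemma}\label{lem:Z}
\begin{enumerate}
\item On the real domain $\tau^2|E|^3\le3$ we have $u\asymp\langle\tau\rangle^{-2/3}$, and each derivative of $Z$ is bounded by a constant times a power of $\langle\tau\rangle$.
\item There is $\rho>0$ such that, for every large $L$, the map $Z$ extends holomorphically to
\[
|\mathrm{Re}\,\tau|\le3L,\qquad|\mathrm{Im}\,\tau|\le3\rho,\qquad|E|\le1/L,\qquad\mathrm{dist}(z,\ZZZ)\le3\rho,
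\]
with values in the domain of $\RRR$.
\end{enumerate}
\end{lemma}

\begin{proof}
The size of $u$ follows from $\tau=\int u^{-2}d\psi$ and the formula above. On this domain $|E|\le Cu$, so $|y|\le C\sqrt u$. In the variables $(\sqrt u,y,\zeta)$, the differential of the vector field is then $\OO(u^{3/2})=\OO(1/\langle\tau\rangle)$. Gronwall's lemma, applied to the successive variational equations, gives the first statement.

The second statement is clear for $\tau$ in a bounded set, if $\rho$ is small. For complex points of $\{N=E\}$ with $u$ and $E/u$ small, one has
\[
\frac{d}{d\tau}u^{-3/2}=\pm\frac3{\sqrt2}\left(1+\OO(|u|+|E/u|)\right),\qquad \frac{d\zeta}{d\tau}=\OO(|u|^2).
\]
Integrating along horizontal lines, we find that $|u|\asymp|\tau|^{-2/3}\gg|E|$ persists up to $|\mathrm{Re}\,\tau|=3L$ and that $\zeta$ changes little.
\end{proof}

\subsection{The pericenter passage and the excursion}
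Let $\chi$ be a smooth function, equal to $1$ on $[-2,2]$ and supported in $(-3,3)$. Consider, for all $\tau\in\RR$, the truncated Hamiltonian
\[
\widehat K=E+\chi(\tau^2E^3)\,\RRR\left(Z(\tau,E,z),\omega s\right).
\]
Along its flow, take $\tau$ as independent variable and put $\theta=\omega(s-\tau)$. Then $x=(\theta,E,z)$ solves an equation $dx/d\tau=X(x,\tau)$, periodic in $\theta$. Since $m$ is arbitrary in Lemma~\ref{lem:average}, Lemma~\ref{lem:Z} gives, for any fixed $j$ and $A$,
\begin{equation}\label{eq:decay}
|D^jX|\le\eta^{3/2}\langle\tau\rangle^{-A}.
\end{equation}
So each solution has limits $x_\pm=(\theta_\pm,E_\pm,z_\pm)$ as $\tau\to\pm\infty$, and we define $S(x_-)=x_+$. By~\eqref{eq:decay}, $\|S-\Id\|_{C^4}\le\eta$. The invariance of the Poincar\'e--Cartan integral between the sections $\tau=\pm L$ shows, as $L\to\infty$, that $S$ is exact symplectic.

By~\eqref{eq:decay}, $|E(\tau)-E_\pm|\le\eta\langle\tau\rangle^{-A}$ for $\pm\tau\ge0$. Hence $\chi=1$ along the solution, which is then a true orbit, as long as
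\begin{equation}\label{eq:true}
\pm\tau\ge0,\qquad\tau^2|E_\pm|^3\le3/2 .
\end{equation}
There are three cases.
\begin{itemize}
\item If $E_+<0$, the range~\eqref{eq:true} contains the next apocenter.
\item If $E_+=0$, the orbit escapes parabolically.
\item If $E_+>0$, then at $\tau=E_+^{-3/2}$ we have $y>0$, $u=\OO(E_+)$ and $N=E_+(1+o(1))$. From there on $|dN/ds|\le u^{10}$, and $1/u$ grows with speed at least $\sqrt{E_+}/2$ as long as $N\ge E_+/2$. So the total change of $N$ is $\OO(E_+^8)$, that of $\zeta$ is $\OO(\sqrt{E_+})$, and the orbit belongs to $HE^+$.
\end{itemize}
The past is treated in the same way.

We identify an apocenter passage with the point where the same excursion crosses $\{y=0\}$ in the new variables. This point can be written with $\tau=\TTT_+$, counting from the previous pericenter, and with $\tau=-\TTT_-$, counting from the next one. Since $Z(\tau,E,z)=Z(\tau-\TTT,E,\sigma_Ez)$, the two descriptions are related by
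\[
(\theta,E,z)\mapsto(\theta+\omega\TTT(E,z),E,\sigma_Ez).
\]
The outgoing coordinates are, by definition, the limit $x_+$ of the first description under the flow of $X$. The incoming coordinates are the limit $x_-$ of the second. By~\eqref{eq:decay}, passing to these limits changes the coordinates by $\OO(\eta|E|^A)$ in $C^2$, for any $A$. The derivatives of $\TTT$ grow only like powers of $1/|E|$, so we obtain the formulas for $\FF$ and $\FF^{-1}$.

All the maps involved preserve the differential of the Poincar\'e--Cartan form, which gives the expression of $\nu$. Finally, $N=-u+\OO(u^2)$ at an apocenter, and $G$, $p_\varphi$ and $w$ change by $\OO(c^{-2})$ during one revolution. This completes the proof of Theorem~\ref{th:return}.

\section{The size of the splitting: proof of Theorem~\ref{th:splitting}}\label{sec:splitting}

\subsection{Approximation by a trigonometric polynomial}

\begin{lemma}\label{lem:poly}
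There are functions $f_\ell$, $\ell\in\ZZ$, holomorphic and bounded by $1$ on a fixed complex neighborhood of $\ZZZ$, with $f_{-\ell}=\overline{f_\ell}$ at real points, and with the following property. For every $\beta'>0$ and every sufficiently large $\ell_0$, if $c$ is large then
\[
\Big\|g-\sum_{|\ell|\le\ell_0}f_\ell(z)e^{i\ell\theta}\Big\|_{C^2}\le e^{-\beta'\omega}.
\]
\end{lemma}

\begin{proof}
Let $L=\eta^{-1/10}$. Follow the flow of $E+\RRR(Z(\tau,E,z),\omega s)$ for real $s\in[-L,L]$, starting at $(\tau,E,z)=(-L-v,0,z)$. Let $g_L(v,z)$ be the final value of $E$. We allow complex values
\[
|\mathrm{Re}\,v|\le L/2,\qquad|\mathrm{Im}\,v|\le\rho,\qquad\mathrm{dist}(z,\ZZZ)\le\rho .
\]
By Lemma~\ref{lem:Z} and Cauchy estimates, $(\tau-s,E,z)$ has speed $\OO(\eta L)$. Its displacement is $\OO(\eta L^2)\ll1/L$, so the solution stays in the domain. Thus $g_L$ is holomorphic and $|g_L|\le1$. For real arguments $\chi=1$ along this solution, and~\eqref{eq:decay} gives $g_L(v,z)=g(\omega v,z)+\OO(L^{-A})$ for every $A$.

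Define
\[
f_\ell(z)=\frac1{\sqrt\pi}\int_{-L/2}^{L/2}g_L(v,z)\,e^{-v^2-i\ell\omega v}\,dv .
\]
Let $g^{[\ell]}(z)$ be the Fourier coefficients of $g$. Since $\pi^{-1/2}\int_\RR e^{-v^2+ij\omega v}dv=e^{-j^2\omega^2/4}$, for real $z$ we have, uniformly in $\ell$,
\[
f_\ell-g^{[\ell]}=\OO\left(L^{-A}+e^{-\omega^2/4}+e^{-L^2/4}\right).
\]
On the other hand, moving the path of integration to $\mathrm{Im}\,v=-\rho\,\mathrm{sign}\,\ell$ gives $f_\ell=\OO(e^{-\rho|\ell|\omega}+e^{-L^2/4})$.

Given $b>0$, take $A$ and $\ell_0$ large. Then $|f_\ell-g^{[\ell]}|\le e^{-b\omega}$ for all $\ell$, and $|g^{[\ell]}|\le\min\{e^{-b\omega},\ell^{-2}\}$ for $|\ell|>\ell_0$. Hence the difference in the statement is $\OO(e^{-b\omega/2})$ in $C^0$. It is bounded in $C^4$, so by interpolation it is $\OO(e^{-b\omega/4})$ in $C^2$. It suffices to take $b=5\beta'$.
\end{proof}

\subsection{From one point to most points}
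The paper~\cite{GMPS22} gives an asymptotic formula for the distance between the invariant manifolds of infinity of the planar problem. We need only the following consequence of it. This is the only place where $m_0\neq m_1$ is used.

\begin{theorem}[\cite{GMPS22}]\label{th:GMPS}
Consider the planar problem with $m_0\ne m_1$ and energy $h$. There is $\beta_0>0$ such that, for every large value of $|\Theta|$, some orbit in $PE^-$ with a prograde, nearly circular binary has the following property. After its first pericenter, at a point where $r\asymp|\Theta|^2$, it is at distance at least $e^{-\beta_0|\Theta|^3}$ from the manifold of orbits which go from that region directly to parabolic infinity.
\end{theorem}

We apply it with $|\Theta|=c/2$. The orbit has $E_-=0$ and $z_-\in\ZZZ$, so $E_+=g(\theta_-,z_-)$. Near the point given by the theorem, $E_+$ is $C^1$ close to $K_0$, whose gradient in $(u,y)$ does not vanish. A displacement of size $\OO(|E_+|)$, within the planar problem and at fixed energy and angular momentum, therefore brings the point to $\{E_+=0\}$. We conclude that $\sup|g|\ge e^{-\beta_1\omega}$ for some constant $\beta_1$.

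By Lemma~\ref{lem:poly}, for all large $\ell_0$ the plurisubharmonic function $v=\omega^{-1}\log a$ then satisfies
\[
v\le0,\qquad\max_\ZZZ v\ge-\beta_1-1 .
\]
The next lemma is proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:psh}
Let $v\le0$ be plurisubharmonic on a fixed complex neighborhood of $\ZZZ$, with $\max_\ZZZ v\ge-b$. Then, for small $\varrho>0$,
\[
\int_\ZZZ|v|\,dz\le Cb,\qquad \int_\ZZZ\Big(\sup_{|z'-z|\le\varrho}v(z')-v(z)\Big)dz\le Cb\,\varrho\log\frac1\varrho,
\]
where $z'$ is complex and $C$ depends only on the domains.
\end{lemma}

We apply the lemma on a slightly larger set than $\ZZZ$. By the first inequality, we can choose $\beta$, independently of $\ell_0$, so that the first condition in~\eqref{def:regular} fails on a set of volume at most $1/(6n^2)$. We then fix $\ell_0$ by Lemma~\ref{lem:poly} with $\beta'=\beta+\gamma$. Since $|g|\le\eta$, this gives the first statement of Theorem~\ref{th:splitting}. By the second inequality with $\varrho=1/c$, the second condition in~\eqref{def:regular} fails on a set whose volume tends to zero.

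\subsection{The mean value of the kick}
We now show that the first two conditions in~\eqref{def:regular} imply the third. By Cauchy estimates, they give
\begin{equation}\label{eq:cauchy}
|D^jf_\ell(z')|\le\eta^{-2\kappa}a(z)\qquad\text{for }j\le2,\quad|z'-z|\le1/(2c).
\end{equation}
In particular, $g$ and its first derivatives are $\OO(\eta^{-2\kappa}a(z))$ on $\TT\times\{z\}$.

Write $S(\theta,0,z)=(\theta_1,g,z_1)$. On $\{E=0\}$ the symplectic form vanishes on the pairs $(\pa_\theta,\pa_{z_i})$, and so
\[
\Omega(\pa_\theta z_1,\pa_{z_i}z_1)=\omega^{-1}\left(\pa_\theta g\,\pa_{z_i}\theta_1-\pa_{z_i}g\,\pa_\theta\theta_1\right).
\]
Since $\pa_zz_1=\Id+\OO(\eta)$ and $c\ll\omega$, this gives $\pa_\theta z_1=\OO(\eta^{-2\kappa}a(z))$. We also know that $|\pa_\theta z_1|\le\eta$. The loop $\theta\mapsto z_1$ therefore encloses a symplectic area $\OO(\eta^{1-2\kappa}a(z))$. By the exactness of $S$, this area equals $\omega^{-1}\oint g\,d\theta_1$. As $\pa_\theta\theta_1=1+\OO(\eta)$, we obtain
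\[
f_0(z)=\OO\left(\omega\eta^{1-2\kappa}a(z)\right),
\]
which proves the third condition.

Thus the points that are not regular have volume at most $1/(3n^2)$. Since $\sigma$ preserves volume, those that are not $n$-regular have volume at most $(2n+1)/(3n^2)\le1/n$. This completes the proof of Theorem~\ref{th:splitting}.

\section{Comparison with the random walk: proof of Theorem~\ref{th:walk}}\label{sec:walk}
In this section constants may depend on $n$ and $\ell_0$. Write
\[
z_j=\sigma^jz,\qquad p_j=p_{z_j},\qquad a_j=a(z_j),\qquad a=a(z),\qquad \Delta=\eta^{1/4}a .
\]
Since $|z_j-z|=\OO(c^{-2})$, condition~\eqref{def:regular} at $z$ and at $z_j$ gives
\begin{equation}\label{eq:ratio}
\eta^\kappa a\le a_j\le\eta^{-\kappa}a,\qquad\text{and hence}\qquad\eta^{1/3}a_j\ll\Delta\ll a_j .
\end{equation}
By~\eqref{def:regular} again, the functions $p_j/a_j$ belong to a fixed compact set of nonconstant trigonometric polynomials. Therefore the measures of the sets
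\begin{equation}\label{eq:sublevel}
\{|p_j'|<\varsigma a_j\}\qquad\text{and}\qquad\{|p_j-t|<\varsigma a_j\}
\end{equation}
tend to zero with $\varsigma$, uniformly in $c$, $z$ and $t\in\RR$.

\subsection{Standard curves}
A \emph{standard curve at step $j$} is a graph $(\theta,e(\theta),\xi(\theta))$ over $\theta\in[0,2\pi]$, in incoming coordinates, such that
\[
\begin{gathered}
-C_j\eta^{-\kappa}a\le e<0,\qquad|e'|,|e''|\le\eta^{1/2}a,\\
|\xi-z_j|\le C_j\eta^{1/2},\qquad|\xi'|,|\xi''|\le\eta^{1/2}.
\end{gathered}
\]
Here $1=C_0<C_1<\dots<C_n$ are suitable constants. We call $e(0)$ the height of the curve. The circles in the first part of Theorem~\ref{th:walk} are standard at step $0$.

\begin{lemma}\label{lem:step}
Consider a standard curve at step $j<n$. Up to a set of measure $o(1)$, the interval $[0,2\pi]$ is the union of a set of points of $HE^+$ and of countably many nonoverlapping intervals $I$ with the following properties.
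\begin{itemize}
\item $\FF\circ S$ maps the piece of the curve over $I$ onto a standard curve at step $j+1$. The uniform probability on $I$ is sent to a measure with density $1+o(1)$ with respect to the uniform one.
\item The height of the new curve differs from $e(0)+p_j(\theta)$ by at most $\Delta$, for every $\theta\in I$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $(\hat\theta,\hat E,\hat z)$ be the image of the curve under $S$, and $(\bar\theta,\bar E,\bar z)$ its image under $\FF\circ S$, both as functions of $\theta$. By~\eqref{def:g}, \eqref{eq:cauchy} at $z_j$, \eqref{eq:ratio} and the first statement of Theorem~\ref{th:splitting},
\begin{equation}\label{eq:kick}
\|\hat E-e(0)-p_j\|_{C^2}\le\eta^{1/3}a_j,\qquad\|\hat\theta-\theta\|_{C^2}=\OO(\eta),\qquad\|\hat z-z_j\|_{C^2}=\OO(\eta^{1/2}).
\end{equation}

Fix $\varsigma>0$ and discard the set $\{|p_j'|<\varsigma a_j\}$. What remains is a bounded number of intervals on which $|\hat E'|\asymp a_j$. The points with $\hat E>0$ belong to $HE^+$. On the subintervals where $\hat E<0$ we have $|\hat E|\le C\eta^{-2\kappa}a_j$. Since $a_j\le2\eta$, it follows that
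\[
\Xi:=\omega|\hat E|^{-5/2}a_j\ge\eta^{-1}.
\]
Now $\bar\theta=\hat\theta+\omega\TTT(\hat E,\hat z)+\OO(|\hat E|^{10})$. By~\eqref{eq:twist}, the derivatives of $\hat z$ contribute to $\bar\theta'$ a term $\OO(\omega|\hat E|^{-3/2}\eta^{1/2})=o(\Xi)$. Hence
\[
|\bar\theta'|\asymp\Xi,\qquad|\bar\theta''|\le C\,\Xi\left(1+\frac{a_j}{|\hat E|}\right),\qquad\frac{|\bar\theta''|}{|\bar\theta'|^2}\le C\left(\frac1\Xi+|\hat E|^{3/2}\right)\le C\eta .
\]

Cut these subintervals at the points where $\bar\theta\in2\pi\ZZ$. Every piece has length $\OO(\eta)$. We discard the incomplete pieces, of which there are at most two in each subinterval. On a complete piece $I$, the last inequality shows that $\log|\bar\theta'|$ varies by $\OO(\eta)$, which gives the claim on the density.

The first two derivatives with respect to $\theta$ are $\OO(a_j)$ for $\bar E$ and $\OO(\eta^{1/2})$ for $\bar z$. Taking $\bar\theta$ as parameter multiplies these bounds by $\OO(\eta)$. Moreover, $\bar E=\hat E+\OO(|\hat E|^{10})$ and $\bar z=z_{j+1}+\OO(\eta^{1/2})$. So the new curve is standard, and the claim on its height follows from~\eqref{eq:kick}. Finally, by~\eqref{eq:sublevel}, we can let $\varsigma\to0$ slowly as $c\to\infty$.
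\end{proof}

\subsection{End of the proof}
For $0\le j\le n$, define the nonincreasing functions
\[
W_j(e)=\Prob\left(e+X_j+\dots+X_i\le0\ \text{ for }j\le i<n\right),\qquad W_n=1 .
\]
We claim that, on a standard curve at step $j$, the proportion of points outside $HE^+$ is at most
\[
W_j(e^*)+o(1),\qquad\text{where }e^*=e(0)-(n-j)\Delta .
\]
This is trivial for $j=n$. Assume it for $j+1$, and let $I$ be one of the intervals of Lemma~\ref{lem:step}. For $\theta\in I$ we have $e^*+p_j(\theta)\le0$, since the new height is negative. By the induction hypothesis, the proportion of $I$ outside $HE^+$ is at most $W_{j+1}(e^*+p_j(\theta))+o(1)$. Adding over all the intervals, we get the bound
\[
\frac1{2\pi}\int_{\{e^*+p_j\le0\}}W_{j+1}(e^*+p_j(\theta))\,d\theta+o(1)=W_j(e^*)+o(1),
\]
and the claim follows.

For the circles in the first part of Theorem~\ref{th:walk}, $e^*\ge-(n+1)\Delta$. So
\[
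W_0(e^*)\le\pi^+(z)+\sum_{j<n}\Prob\left(0\le X_0+\dots+X_j\le(n+1)\Delta\right).
\]
Each term of the sum is $o(1)$. This follows from~\eqref{eq:ratio} and~\eqref{eq:sublevel} after conditioning on $X_0,\dots,X_{j-1}$. The first part of the theorem is proved.

For the second part we use curves in outgoing coordinates, steps $j=-1,\dots,-n$, and the map $\FF^{-1}\circ S^{-1}$. If $(\hat\theta,\hat E,\hat z)$ is the image of such a curve under $S^{-1}$, then~\eqref{def:g} gives
\[
\hat E=\frac{e-g(\hat\theta,\hat z)}{1+g_1(\hat\theta,\hat E,\hat z)} .
\]
Hence~\eqref{eq:kick} holds with $-p_j$ in place of $p_j$. The rest of the argument is unchanged, and leads to $\pi^-(z)$.

\section{The restricted problem: proof of Theorem~\ref{th:restricted}}\label{sec:restricted}
In this section we use the original polar variables of~\cite{GMS16}. Thus $r$, $y$ and $G$ are the radius, the radial velocity and the angular momentum of the massless body, and $\phi$ is its polar angle in the rotating frame. Then
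\[
H=\frac{y^2}2+\frac{G^2}{2r^2}-\frac1r-U(r,\phi),\qquad\mathcal J=H-G,\qquad\dot\phi=\frac G{r^2}-1,
\]
where $U=\OO(r^{-3})$ is analytic in $1/r$. We denote by $H^\pm$ and $P^\pm$ the hyperbolic and the parabolic motions. The sets $H^\pm$ are open and the sets $P^\pm$ have measure zero.

For $G_0$ large, the level $\mathcal J=-G_0$ has one component $\MM$ on which $r$ is unbounded. It contains all the oscillatory motions, $r\ge\sqrt{G_0}$ on it, and the sets $\MM\cap\{r\le R\}$ are compact. We use two known facts.
\begin{itemize}
\item For $R$ large, the orbits which arrive at $\{r=R\}$ directly from parabolic infinity form a graph over $\phi$. The same holds for those which leave, and each graph separates hyperbolic orbits from returning ones~\cite{McG73,LS80}.
\item For $G_0$ large, $P^-$ and $P^+$ intersect transversally~\cite{GMS16}.
\end{itemize}
Consequently, there is an angle $\phi_*$ such that the parabolic orbit which arrives at $r=R$ with $\phi=\phi_*$ belongs to $H^+$.

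\subsection{The set of trapped orbits}
Let $\NNN=\MM\setminus(H^-\cup H^+)$, which is closed and invariant. As long as $H\ge1/2$, one has $d^2(r^2)/dt^2\ge1$. Since $\dot H=\OO(r^{-3})$, the energy then changes by $\OO(1/G_0)$ in total. So an orbit which reaches $H\ge1$ is hyperbolic. Hence, on $\NNN$,
\[
|G-G_0|=|H|\le1,\qquad|y|\le2,\qquad r\ge G/2,\qquad-1<\dot\phi<-1/2 .
\]
In particular, $\NNN_0=\NNN\cap\{\phi=0\}$ is a global section for $\NNN$. Near $\NNN_0$, the Poincar\'e map $\PP$ preserves the area $dr\wedge dy$. We fix $R$ so large that $\ddot r<-1/(2r^2)$ on $\NNN\cap\{r\ge R\}$.

\begin{lemma}\label{lem:compact}
Every connected component of $\NNN_0$ is compact.
\end{lemma}

\begin{proof}
For $x\in\NNN_0$ with $r>R$, let $\tau_\pm(x)\in(0,\infty]$ be the angle $|\Delta\phi|$ swept, forwards or backwards, until the orbit reaches $r=R$. Let $\tau=\min\{\tau_+,\tau_-\}$, and put $\tau=0$ where $r\le R$. Since $r(t)$ is strictly concave in $\{r\ge R\}$, the function $\tau$ is finite and continuous on $\NNN_0$. Moreover, $r\le R+4\tau$.

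We claim that $\tau_+$ omits the value $2\pi k-\phi_*$ for all large $k$. Otherwise, there would be points of $\NNN$ with $r=R$, $y<0$ and $\phi=\phi_*$ at the end of arbitrarily long stays in $\{r>R\}$. A limit of such points belongs to $\NNN$, and its whole past lies in $\{r\ge R\}$. By concavity it comes from infinity, and it is not in $H^-$. It is therefore the parabolic point with angle $\phi_*$, which belongs to $H^+$. This is a contradiction.

The reversibility $(y,\phi)\mapsto(-y,-\phi)$ exchanges $\tau_+$ and $\tau_-$, so $\tau$ omits the same values. Thus $\tau$, and with it $r$, is bounded on every connected subset of $\NNN_0$.
\end{proof}

If a set has pairwise disjoint images, under $\PP$ or under the time one map, then almost all of its orbits visit each compact set only finitely many times. These orbits belong to $H^+\cup P^+$. This has two consequences. First, $H^-\setminus H^+$ has measure zero. Second, a component $\mathcal C$ of $\NNN_0$ with positive area meets one of its images $\PP^k\mathcal C$, $k\geq1$, and so coincides with it. By Lemma~\ref{lem:compact},
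\begin{equation}\label{eq:bounded}
\text{a component of }\NNN_0\text{ with positive area contains only bounded orbits.}
\end{equation}

\subsection{Nowhere density and Lyapunov exponents}
By reversibility, it is enough to consider $OS^+$. Suppose that it is dense in a nonempty open set. This open set misses $H^+$, because $H^+$ is open. Its intersection with $H^-$ is then open and of measure zero, hence empty. So the open set lies in $\NNN$, and $\NNN_0$ contains a disc with an oscillatory point. This contradicts~\eqref{eq:bounded}, and proves the first statement of Theorem~\ref{th:restricted}.

Suppose now that a subset of $OS^+$ of positive measure has a nonzero exponent. Up to a set of measure zero, it lies in $\NNN$. In the variables $(1/r,y)$, and with $\phi$ as time, the vector field is analytic across $1/r=0$ and of size $\OO(r^{-2})$. In these variables the closure of $\NNN_0$ is a compact invariant set of a smooth map, and $\log\|D\PP^{\pm1}\|\le C/r$. The change of variables does not affect the exponents, since $r=\OO(t)$.

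An orbit with a nonzero exponent must therefore visit some set $\{r\le R'\}$ with positive frequency. By the ergodic theorem, the points of $\NNN_0$ for which this frequency exceeds a given positive number form a set of finite area. So there is an invariant set $A\subset\NNN_0\cap OS^+$, of finite positive area, on which the two exponents are nonzero and opposite.

The restriction of the area to $A$ is an absolutely continuous invariant measure. Its conditional measures on stable and unstable curves have strictly positive densities (\cite{Pes77} and~\cite[Corollary~6.1.4]{LY85}). Hence the local stable and unstable curves of almost every point of $A$ lie in the closure of $A$, and so in $\NNN_0$. Take a Pesin set of such points with positive area and small diameter. The unstable curve of each of its points meets the stable curve of every other one. This set therefore lies in a single component of $\NNN_0$, which again contradicts~\eqref{eq:bounded}. The proof of Theorem~\ref{th:restricted} is complete.

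\appendix
\section{Plurisubharmonic functions on the real domain: proof of Lemma~\ref{lem:psh}}\label{app}
We begin with one variable. Let $v\le0$ be subharmonic on $\{|t|<4\}$. By the Riesz representation and Harnack's inequality, on $\{|t|<2\}$ we can write
\[
v(t)=v_0(t)+\int\log|t-t'|\,d\mathfrak m(t'),\qquad\|v_0\|_{C^1}+\|\mathfrak m\|\le C|v(0)|,
\]
where $\mathfrak m$ is a positive measure on $\{|t'|\le3\}$. Moving $t$ by at most $\varrho$ increases $\log|t-t'|$ by at most $\log(1+\varrho/|t-t'|)$. Integrating over real $t$, we obtain
\begin{equation}\label{eq:onedim}
\int_{-1}^1|v|\,dt\le C|v(0)|,\qquad\int_{-1}^1\Big(\sup_{|t''-t|\le\varrho}v(t'')-v(t)\Big)dt\le C|v(0)|\,\varrho\log\frac1\varrho .
\end{equation}

Now let $v$ be as in the lemma, and let $\mathcal Q$ be a real cube of small fixed side centered at a point $x$ near $\ZZZ$. Applying the first inequality in~\eqref{eq:onedim} to one coordinate after another, we get $\int_{\mathcal Q}|v|\le C|v(x)|$.

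Put $v^{(0)}=v$ and $v^{(i)}(z)=\sup_{|t|\le\varrho}v^{(i-1)}(z+te_i)$, where $e_i$ is the $i$-th coordinate vector. These functions are plurisubharmonic and lie between $v$ and $0$. We apply the second inequality in~\eqref{eq:onedim} in the $i$-th coordinate, and the first one in the others. This gives
\[
\int_{\mathcal Q}\left(v^{(i)}-v^{(i-1)}\right)dz\le C|v(x)|\,\varrho\log\frac1\varrho .
\]
Adding over $i$, we obtain both estimates of the lemma on $\mathcal Q$, with $|v(x)|$ in place of $b$.

Finally, start at a point where $|v|\le b$. By the first estimate, every subcube of fixed size contains a point where $|v|\le Cb$, which can be taken as a new center. Since $\ZZZ$ is compact and connected, a bounded number of such steps covers it. This proves the lemma.

\begin{thebibliography}{GMPS22}

\bibitem[Ale81]{Ale81} V.~M. Alekseev. Final motions in the three-body problem and symbolic dynamics. \emph{Russian Math. Surveys}, 36(4):181--200, 1981.

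\bibitem[Cha22]{Cha22} J.~Chazy. Sur l'allure du mouvement dans le probl\`eme des trois corps quand le temps cro\^{\i}t ind\'efiniment. \emph{Ann. Sci. \'Ecole Norm. Sup.}, 39:29--130, 1922.

\bibitem[CV89]{CV89} B.~V. Chirikov and V.~V. Vecheslavov. Chaotic dynamics of comet Halley. \emph{Astron. Astrophys.}, 221:146--154, 1989.

\bibitem[Dol08]{Dol08} D.~Dolgopyat. Bouncing balls in non-linear potentials. \emph{Discrete Contin. Dyn. Syst.}, 22:165--182, 2008.

\bibitem[GK26]{GK26} A.~Gorodetski and V.~Kaloshin. On the Hausdorff dimension of oscillatory motions in three-body problems. arXiv:2610.25750, 2026.

\bibitem[GKZ19]{GKZ19} M.~Guardia, V.~Kaloshin, and J.~Zhang. Asymptotic density of collision orbits in the restricted circular planar 3 body problem. \emph{Arch. Ration. Mech. Anal.}, 233:799--836, 2019.

\bibitem[GMP24]{GMP24} M.~Garrido, P.~Mart\'in, and J.~Paradela. Parabolic saddles and Newhouse domains in Celestial Mechanics. arXiv:2411.02761, 2024.

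\bibitem[GMPS22]{GMPS22} M.~Guardia, P.~Mart\'in, J.~Paradela, and T.~M. Seara. Hyperbolic dynamics and oscillatory motions in the 3 Body Problem. arXiv:2207.14351, 2022.

\bibitem[GMS16]{GMS16} M.~Guardia, P.~Mart\'in, and T.~M. Seara. Oscillatory motions for the restricted planar circular three body problem. \emph{Invent. Math.}, 203:417--492, 2016.

\bibitem[LS80]{LS80} J.~Llibre and C.~Sim\'o. Oscillatory solutions in the planar restricted three-body problem. \emph{Math. Ann.}, 248:153--184, 1980.

\bibitem[LY85]{LY85} F.~Ledrappier and L.-S. Young. The metric entropy of diffeomorphisms, I. \emph{Ann. of Math.}, 122:509--539, 1985.

\bibitem[McG73]{McG73} R.~McGehee. A stable manifold theorem for degenerate fixed points with applications to celestial mechanics. \emph{J. Differential Equations}, 14:70--88, 1973.

\bibitem[Moe07]{Moe07} R.~Moeckel. Symbolic dynamics in the planar three-body problem. \emph{Regul. Chaotic Dyn.}, 12:449--475, 2007.

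\bibitem[Mos73]{Mos73} J.~Moser. \emph{Stable and random motions in dynamical systems}. Princeton University Press, 1973.

\bibitem[Nei84]{Nei84} A.~I. Neishtadt. The separation of motions in systems with rapidly rotating phase. \emph{Prikl. Mat. Mekh.}, 48:197--204, 1984.

\bibitem[Pes77]{Pes77} Ya.~B. Pesin. Characteristic Lyapunov exponents and smooth ergodic theory. \emph{Russian Math. Surveys}, 32(4):55--114, 1977.

\bibitem[Pet86]{Pet86} T.~Y. Petrosky. Chaos and cometary clouds in the solar system. \emph{Phys. Lett. A}, 117:328--332, 1986.

\bibitem[Sit60]{Sit60} K.~Sitnikov. The existence of oscillatory motions in the three-body problem. \emph{Soviet Physics Dokl.}, 5:647--650, 1960.

\end{thebibliography}
\end{document}
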